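\documentclass[reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}

\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Blow-up for 3d Maxwell-Dirac and Yang-Mills-Dirac]{Finite-time blow-up for Maxwell-Dirac and Yang-Mills-Dirac systems in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The massless Maxwell-Dirac equations in three space dimensions, for three spinor fields with charges $1,1,-1$, are shown to develop singularities from smooth, compactly supported data. The proof rests on an explicit solution which is real analytic outside a single point of space-time, where the spinors concentrate in $L^2$. Past this point the solution has infinitely many continuations as a weak solution with conserved charges. The same construction gives finite-time blow-up for Yang-Mills-Dirac systems, for example for $\mathrm{SU}(2)$ with two doublets, and for the classical field equations of the Standard Model with arbitrary coupling constants.
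\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the massless Maxwell-Dirac system for $N$ species of particles on $\R^{1+3}$,
\begin{subequations}\label{MD}
\begin{align}
  \label{MDa}
  -i\gamma^\mu (\partial_\mu + i e_j A_\mu) \psi_j &= 0 \qquad (j=1,\dots,N),
  \\
  \label{MDb}
  \partial_\mu F^{\mu\nu} &= \sum_{j=1}^N e_j \psi_j^* \gamma^0\gamma^\nu \psi_j.
\end{align}
\end{subequations}
Here the spinors $\psi_j$ take values in $\C^4$, the real numbers $e_j$ are their electric charges, $A = A_\mu dx^\mu$ is a real one-form, and $F_{\mu\nu} = \partial_\mu A_\nu - \partial_\nu A_\mu$. A star denotes the conjugate transpose and a bar the complex conjugate. Points are written $(t,x)$ with $x = (x_1,x_2,x_3)$, and $\partial_0 = \partial_t$, $\partial_k = \partial/\partial x_k$. Greek indices are raised with the metric $\diag(1,-1,-1,-1)$. In terms of the Pauli matrices
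\[
  \sigma_1 = \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix},
  \qquad
  \sigma_2 = \begin{pmatrix} 0 & -i \\ i & 0 \end{pmatrix},
  \qquad
  \sigma_3 = \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix},
\]
the Dirac matrices are taken to be
\[
  \gamma^0 = \begin{pmatrix} 0 & I \\ I & 0 \end{pmatrix},
  \qquad
  \gamma^k = \begin{pmatrix} 0 & -\sigma_k \\ \sigma_k & 0 \end{pmatrix}.
\]

Three properties of \eqref{MD} frame the problem. The first is the invariance under the gauge transformations $A \to A + d\chi$, $\psi_j \to e^{-ie_j\chi}\psi_j$. These do not change $\abs{\psi_j}$, nor the electric and magnetic fields
\[
  E = (F_{01},F_{02},F_{03}), \qquad B = -(F_{23},F_{31},F_{12}).
\]
The Cauchy data are the values of $(\psi_j,A_1,A_2,A_3,E)$ at a given time. They must obey the Gauss law
\begin{equation}\label{Gauss}
  \nabla \cdot E = \sum e_j \abs{\psi_j}^2.
\end{equation}

The second is that each of the quantities
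\begin{equation}\label{Charge}
  \int_{\R^3} \abs{\psi_j(t,x)}^2 \, dx
\end{equation}
is independent of time. As is customary, we call this the conservation of charge. The energy is also conserved, but it has no sign, so it gives no a priori bound.

The third is the invariance under conformal maps, and in particular under the scaling $\psi_j \to \lambda^{3/2}\psi_j(\lambda t,\lambda x)$, $A_\mu \to \lambda A_\mu(\lambda t,\lambda x)$, which preserves \eqref{Charge}. Thus the charge is critical in three space dimensions, while it is subcritical in one and two. The question is whether it still prevents singularities in the critical case.

Let us recall what is known, starting with $N=1$. In one space dimension, global existence goes back to Chadam \cite{Chadam}. Selberg and Tesfahun \cite{ST1} proved global well-posedness for spinor data in $L^2$ and ill-posedness below $L^2$. Their existence proof uses little more than the conservation of charge and d'Alembert's formula, so it is insensitive to the number of spinors and to the signs of the $e_j$. In two dimensions, global well-posedness in the charge class is due to D'Ancona and Selberg \cite{DS}. In three dimensions, D'Ancona, Foschi and Selberg \cite{DFS} proved local well-posedness for spinors in $H^s$, $s>0$, and this fails for $s<0$ by \cite{ST2}. Global solutions have been constructed for small data \cite{Georgiev, FST, Psarelli, HIS, ChoLee}, and there are stationary solutions when the mass is positive \cite{EGS}.

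For several species, Ginoux and M\"uller \cite{GM} proved global existence for \eqref{MD} with small data of zero total electric charge. This builds on the small data theorem of Choquet-Bruhat and Christodoulou \cite{CBC} for the Yang-Mills-Higgs-Dirac equations. See also \cite{DLW} for the stability of the Higgs vacuum in an abelian model. If the spinors are removed, the energy is positive and no smallness is needed, by the theorem of Eardley and Moncrief \cite{EM}.

With spinors present, we are not aware of any earlier result that decides, for one of these gauge theories on $\R^{1+3}$, whether all smooth solutions are global. Our first main result is that for \eqref{MD} they need not be. We write $H^\infty = \bigcap_s H^s(\R^3)$.

\begin{theorem}\label{Thm1}
Let $N=3$ and $(e_1,e_2,e_3) = (1,1,-1)$. Then \eqref{MD} has a real analytic solution $(\psi,A)$ on $\R^{1+3} \setminus \{0\}$ with the following properties.
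\begin{itemize}
\item[(i)] $(\psi,A) \in C^\infty(\R \setminus \{0\}; H^\infty)$.
\item[(ii)] $\abs{\psi_3(t,0)} = 4\sqrt3 \, \abs{t}^{-3}$ and $\abs{B(t,0)} = 12 \, t^{-4}$ for $t \neq 0$.
\item[(iii)] $\psi_j(0,\cdot) \in L^2(\R^3)$, and in the weak sense of measures
\[
  \abs{\psi_j(t,\cdot)}^2 \longrightarrow \abs{\psi_j(0,\cdot)}^2 + m_j \delta_0 \quad \text{as $t \to 0$},
\]
where $(m_1,m_2,m_3) = (36\pi^2,12\pi^2,48\pi^2)$.
\end{itemize}
Moreover, there are data in $C_c^\infty(\R^3)$ at time $t=-1$, satisfying \eqref{Gauss}, for which \eqref{MD} has no smooth solution on $[-1,0] \times \R^3$.
\end{theorem}

The solution is given in closed form by \eqref{Spinors}, \eqref{Profiles} and \eqref{PQ}--\eqref{Explicit} below, with $b=0$.

\begin{remark}
Statements (ii) and (iii) are gauge invariant. By (iii), in every gauge $\psi_j(t)$ has no limit in $L^2$ as $t \to 0$, and its norms in $L^p$, $p>2$, and in $H^s$, $s>0$, tend to infinity. To put the solution in Lorenz gauge for $t<0$, one solves $\square\chi = -\partial^\mu A_\mu$ with zero data at $t=-1$. This preserves the class $C^\infty((-\infty,0);H^\infty)$.
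\end{remark}

\begin{remark}
Compactly supported data satisfying \eqref{Gauss} have zero total electric charge. Hence the smallness assumption in \cite{GM} cannot be dropped, even on Minkowski space.
\end{remark}

\begin{remark}
The proof consists in finding a time-independent solution of finite charge and applying a conformal inversion. The model for this is the pseudo-conformal blow-up for the $L^2$-critical Schr\"odinger equation \cite{Weinstein}, and the use of conformal maps to generate solutions of nonlinear Dirac equations is classical \cite{FZ}.

The magnetic part of our static solution is the field of Loss and Yau \cite{LY}. The frame in which we compute comes from the description of their zero mode on the three-sphere \cite{ES, RS}. Such zero modes are known to solve first order systems in which $B$ itself is proportional to the spinor current \cite{AMN, RS}. What is new here is that, once a suitable electric potential is added, three zero modes combine to produce exactly the source required by Maxwell's equations.
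\end{remark}

\begin{remark}
The construction needs charges of both signs. We do not settle the cases $N=1$ and $N=2$, and we do not claim that the blow-up is stable. A mass term can be included if a scalar field is also present (Remark \ref{MassRemark}), but not otherwise by this method.
\end{remark}

It is natural to ask whether the evolution can be continued uniquely in a weaker sense.

\begin{definition}
A \emph{conservative weak solution} is a pair $(\psi,A) \in L^\infty_{\mathrm{loc}}(\R;L^2(\R^3))$ which satisfies \eqref{MD} in the sense of distributions on $\R^{1+3}$, and for which each of the integrals \eqref{Charge} is equal to a constant for almost every $t$.
\end{definition}

Our second main result says that uniqueness is lost at the singularity. An analogous phenomenon for the Schr\"odinger equation was found by Merle \cite{Merle}.

\begin{theorem}\label{Thm2}
For the charges in Theorem \ref{Thm1} there is a family of conservative weak solutions, indexed by $b \in \R^3$ and locally Lipschitz on $\R^{1+3} \setminus \{0\}$, which agree with the solution of Theorem \ref{Thm1} outside the cone $t > \abs{x}$. In particular they have the same $H^\infty$ data at $t=-1$. No two of them are gauge equivalent.
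\end{theorem}

Section \ref{BlowupSection} contains the construction of the singular solution. In Section \ref{GenericSection} we localise the data, and we do so for a general class of Yang-Mills-Higgs-Dirac systems. The outcome, Theorem \ref{Thm3}, is that blow-up also occurs for non-abelian gauge groups and for the classical Standard Model. Theorem \ref{Thm2} is proved in Section \ref{WeakSection}.

\section{An explicit singular solution of Maxwell-Dirac}\label{BlowupSection}

In this section we prove parts (i)--(iii) of Theorem \ref{Thm1}. From now on, $(e_1,e_2,e_3) = (1,1,-1)$.

\subsection{Preliminaries}

\subsubsection{Two-component spinors}

Set $(\sigma_\pm^\mu) = (I,\pm\sigma_1,\pm\sigma_2,\pm\sigma_3)$, so that $\gamma^0\gamma^\mu = \diag(\sigma_+^\mu,\sigma_-^\mu)$. We shall solve the following system for $A$ and three $\C^2$-valued functions $u_j$:
\begin{subequations}\label{Weyl}
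\begin{align}
  \label{WeylA}
  \sigma_+^\mu (\partial_\mu + iA_\mu) u_j &= 0 \qquad (j=1,2,3),
  \\
  \label{WeylB}
  \partial_\mu F^{\mu\nu} &= \sum e_j u_j^* \sigma_+^\nu u_j.
\end{align}
\end{subequations}
Let $u^c = \sigma_2 \overline u$ be the charge conjugate of $u$. Since $\sigma_2 \overline{\sigma_+^\mu} = \sigma_-^\mu \sigma_2$, a solution $u$ of \eqref{WeylA} satisfies
\begin{equation}\label{Conjugate}
  \sigma_-^\mu (\partial_\mu - iA_\mu) u^c = 0,
  \qquad
  (u^c)^* \sigma_-^\nu u^c = u^* \sigma_+^\nu u.
\end{equation}
Thus \eqref{Weyl} implies \eqref{MD} for
\begin{equation}\label{Spinors}
  \psi_1 = \begin{pmatrix} u_1 \\ 0 \end{pmatrix},
  \qquad
  \psi_2 = \begin{pmatrix} u_2 \\ 0 \end{pmatrix},
  \qquad
  \psi_3 = \begin{pmatrix} 0 \\ u_3^c \end{pmatrix}.
\end{equation}

\subsubsection{The conformal inversion}

Write
\[
  \kappa = t^2 - \abs{x}^2, \qquad S_\pm = t \pm \sigma \cdot x, \qquad \iota(t,x) = \kappa^{-1}(-t,x).
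\]
Then $S_+S_- = \kappa$, and $\iota$ is a diffeomorphism of $\{\kappa > 0\}$ which pulls the Minkowski metric back to $\kappa^{-2}$ times itself. We need the following explicit form of the conformal invariance.

\begin{lemma}\label{InversionLemma}
If $(v_j,a)$ is a smooth solution of \eqref{Weyl} on $\R^{1+3}$, then
\[
  u_j = \kappa^{-2} S_+ \, (v_j \circ \iota), \qquad A = \iota^* a
\]
is a solution on $\{\kappa > 0\}$. Here $\iota^*$ denotes the pullback of forms.
\end{lemma}

\begin{proof}
We have $\sigma_+^\mu \partial_\mu \kappa = 2S_-$ and $\sigma_+^\mu\partial_\mu S_+ = 4$, hence $\sigma_+^\mu\partial_\mu(\kappa^{-2}S_+) = 0$. Next,
\begin{equation}\label{Intertwine}
  (\sigma_+^\mu \partial_\mu \iota^\nu) S_+ = \kappa^{-1} S_- \sigma_+^\nu.
\end{equation}
Indeed, the left side equals $\kappa^{-1}(2t - S_+)$ for $\nu=0$, and $\kappa^{-1}(\sigma_k S_+ - 2x_k)$ for $\nu=k$. By the chain rule,
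\[
  \sigma_+^\mu(\partial_\mu + iA_\mu) u_j = \kappa^{-3} S_- \left[ \sigma_+^\nu (\partial_\nu + ia_\nu) v_j \right] \circ \iota = 0.
\]
From \eqref{Intertwine} we also get
\[
  (u_j^* \sigma_+^\lambda u_j) \, \partial_\lambda \iota^\nu = \kappa^{-4} (v_j^* \sigma_+^\nu v_j) \circ \iota.
\]
Finally, let $g$ be the pulled back metric. Then $\sqrt{\abs{\det g}} = \kappa^{-4}$, and the expression $\sqrt{\abs{\det g}}\, g^{\mu\alpha}g^{\lambda\beta}$ is the same as for the Minkowski metric. So the divergence of $F$ with respect to $g$ is $\kappa^4 \partial_\mu F^{\mu\lambda}$. As $\iota$ is an isometry from $g$ to the Minkowski metric,
\[
  (\partial_\mu F^{\mu\lambda}) \, \partial_\lambda\iota^\nu = \kappa^{-4} \left[ \partial_\mu (\partial^\mu a^\nu - \partial^\nu a^\mu) \right] \circ \iota.
\]
The last two displays give \eqref{WeylB}.
\end{proof}

\subsubsection{A moving frame on $\R^3$}

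Let
\[
  w = 1 + \abs{x}^2, \qquad U = w^{-1/2}(I + i\sigma\cdot x).
\]
The matrix $U$ is unitary, so $U\sigma_k U^* = \sigma \cdot n_k$ defines a positively oriented orthonormal frame $n_1,n_2,n_3$. With $\mathbf e_k$ the standard basis vectors,
\[
  w \, n_k = (1-\abs{x}^2) \mathbf e_k + 2x_k x + 2 \, \mathbf e_k \times x,
  \qquad n_k \cdot x = x_k.
\]
Introduce the vector fields $K_k = \frac{w}{2} n_k \cdot \nabla$ and the functions
\[
  y_0 = \frac2w - 1, \qquad y = \frac{2x}{w}, \qquad p = y_0 + iy_3, \qquad q = y_2 + iy_1.
\]
Note that $\abs{p}^2 + \abs{q}^2 = 1$. From $K_k w = wx_k$ we find $K_k y_0 = -y_k$ and $K_k y = y_0 \mathbf e_k + \mathbf e_k \times y$, that is,
\begin{equation}\label{Table}
  K_1(p,q) = (iq,ip), \qquad K_2(p,q) = (-q,p), \qquad K_3(p,q) = (ip,-iq).
\end{equation}
Taking complex conjugates, one sees that \eqref{Table} remains true if $(p,q)$ is replaced by $(-\overline q,\overline p)$. Evaluating both sides on $K_1,K_2,K_3$, we also obtain
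\begin{equation}\label{Hopf}
  \frac2w \, n_3 \cdot dx = \im ( \overline p \, dp - \overline q \, dq ).
\end{equation}

We write spinors in the form $v = w^{-1}Uf$. Since
\[
  -i\sigma\cdot\nabla (w^{-1}U) = w^{-5/2} \bigl( 3w + 3i(\sigma\cdot x)(I+i\sigma\cdot x) \bigr) = 3w^{-2}U
\]
and $U^*\sigma_l U = \sum_k (n_k)_l \, \sigma_k$, we then have
\begin{equation}\label{DiracFrame}
  -i\sigma\cdot\nabla v = 2w^{-2} U \left( \tfrac32 + \mathcal K \right) f,
  \qquad
  \mathcal K = -i \begin{pmatrix} K_3 & K_1 - iK_2 \\ K_1 + iK_2 & -K_3 \end{pmatrix},
\end{equation}
as well as
\begin{equation}\label{CurrentFrame}
  \abs{v}^2 = w^{-2} \tr(ff^*),
  \qquad
  v^*\sigma v = w^{-2} \sum_k \tr(\sigma_k ff^*) \, n_k.
\end{equation}

\subsection{Proof of Theorem \ref{Thm1}, parts (i)--(iii)}

\subsubsection{Step 1: A static solution}

For time-independent $v_j$ and $a = \Phi \, dt - \mathbf a \cdot dx$, the system \eqref{Weyl} reads
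\begin{subequations}\label{Static}
\begin{gather}
  \label{StaticA}
  \sigma\cdot(-i\nabla - \mathbf a) v_j + \Phi v_j = 0,
  \\
  \label{StaticB}
  -\Delta\Phi = \sum e_j \abs{v_j}^2,
  \qquad
  \curl\curl \mathbf a = \sum e_j v_j^*\sigma v_j.
\end{gather}
\end{subequations}

\begin{lemma}\label{StaticLemma}
The system \eqref{Static} is solved by $\Phi = -6/w$, $\mathbf a = 3n_3/w$ and $v_j = w^{-1}Uf_j(p,q)$, where
\begin{equation}\label{Profiles}
  f_1 = \sqrt6 \begin{pmatrix} q \\ 2p-1 \end{pmatrix},
  \qquad
  f_2 = \sqrt6 \begin{pmatrix} \overline p \\ -2\overline q \end{pmatrix},
  \qquad
  f_3 = \sqrt{48} \begin{pmatrix} 0 \\ 1 \end{pmatrix}.
\end{equation}
Moreover, $\norm{v_j}_{L^2}^2 = m_j$, with $m_j$ as in Theorem \ref{Thm1}.
\end{lemma}

\begin{proof}
We have $(\sigma\cdot\mathbf a) U = 3w^{-1} U\sigma_3$. So by \eqref{DiracFrame}, equation \eqref{StaticA} for $v = w^{-1}Uf$ becomes $(\frac32 + \mathcal K - \frac32\sigma_3 - 3)f = 0$, or
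\begin{equation}\label{ZeroMode}
  \mathcal K f = \diag(3,0) f.
\end{equation}
The constant $(0,1)^\intercal$ is a solution. So is $(q,2p)^\intercal$, since by \eqref{Table}
\[
  \mathcal K \begin{pmatrix} q \\ 2p \end{pmatrix}
  = -i \begin{pmatrix} -iq + 4iq \\ 2ip - 2ip \end{pmatrix}
  = \begin{pmatrix} 3q \\ 0 \end{pmatrix}.
\]
Replacing $(p,q)$ by $(-\overline q,\overline p)$ gives a third solution $(\overline p,-2\overline q)^\intercal$. The $f_j$ are linear combinations of these three, which proves \eqref{StaticA}.

Now we compute the left sides of \eqref{StaticB}. First,
\begin{equation}\label{Rho}
  -\Delta\Phi = 12 w^{-3} (\abs{x}^2 - 3) = -12 w^{-2}(1+2y_0).
\end{equation}
The vector field $W = wn_3$ satisfies
\[
  \curl W = 4\mathbf e_3 + 4 \, \mathbf e_3 \times x,
  \qquad
  x \times W = -(1-\abs{x}^2) \, \mathbf e_3 \times x + 2\abs{x}^2 \mathbf e_3 - 2x_3x,
\]
hence $w \curl W - 4 x \times W = 4W$. As $\mathbf a = 3w^{-2}W$, this means that
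\begin{equation}\label{Bfield}
  \curl \mathbf a = 4w^{-1} \mathbf a = 12 w^{-2} n_3.
\end{equation}
Taking the curl once more, and using $x = \sum x_k n_k$, we get
\begin{equation}\label{Current}
\begin{aligned}
  \curl\curl\mathbf a &= 48 w^{-3} n_3 - 24 w^{-3} \, x \times n_3
  \\
  &= w^{-2} \bigl( -12 y_2 \, n_1 + 12 y_1 \, n_2 + 24(1+y_0) \, n_3 \bigr).
\end{aligned}
\end{equation}

For the right sides we use $\abs{p}^2+\abs{q}^2=1$ to obtain
\begin{align*}
  \Theta := \sum e_j f_jf_j^*
  &= 6 \begin{pmatrix} \abs{q}^2 + \abs{p}^2 & q(2\overline p - 1) - 2\overline p q \\ \overline q(2p-1) - 2p\overline q & \abs{2p-1}^2 + 4\abs{q}^2 - 8 \end{pmatrix}
  \\
  &= 6 \begin{pmatrix} 1 & -q \\ -\overline q & -3-4y_0 \end{pmatrix}.
\end{align*}
Therefore
\begin{alignat*}{2}
  \tr\Theta &= -12(1+2y_0), &\qquad \tr(\sigma_1\Theta) &= -12y_2,
  \\
  \tr(\sigma_2\Theta) &= 12y_1, &\qquad \tr(\sigma_3\Theta) &= 24(1+y_0).
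\end{alignat*}
Inserting this in \eqref{CurrentFrame} and comparing with \eqref{Rho} and \eqref{Current} proves \eqref{StaticB}.

Finally, the integrals of $w^{-2}$, $w^{-3}$ and $w^{-4}$ over $\R^3$ are $\pi^2$, $\pi^2/4$ and $\pi^2/8$. Hence $\int w^{-2}y_0 \, dx = -\pi^2/2$ and $\int w^{-2}\abs{q}^2 \, dx = \pi^2/3$. The values of $\norm{v_j}_{L^2}^2$ now follow from
\[
  \abs{f_1}^2 = 6(5 - 3\abs{q}^2 - 4y_0), \qquad \abs{f_2}^2 = 6(1+3\abs{q}^2), \qquad \abs{f_3}^2 = 48. \qedhere
\]
\end{proof}

\subsubsection{Step 2: Inversion and continuation across the light cone}

Fix $b \in \R^3$. Only $b=0$ is needed for Theorem \ref{Thm1}, but the general case will be used in Section \ref{WeakSection}. We translate the static solution by $b$ and apply Lemma \ref{InversionLemma}. The static fields are then evaluated at $x/\kappa - b = z/\kappa$, where we set
\[
  z = x - \kappa b, \qquad \Lambda = \kappa^2 + \abs{z}^2.
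\]
At this point $w$ has the value $\Lambda/\kappa^2$, and $p$ and $q$ have the values
\begin{equation}\label{PQ}
  P = -1 + \frac{2\kappa(\kappa + iz_3)}{\Lambda},
  \qquad
  Q = \frac{2\kappa(z_2+iz_1)}{\Lambda}.
\end{equation}
Using \eqref{Hopf} and $d(-t/\kappa) = \kappa^{-2}(t \, d\kappa - \kappa \, dt)$, we find that the transformed solution is
\begin{subequations}\label{Explicit}
\begin{align}
  \label{ExplicitA}
  u_j^b &= \Lambda^{-3/2} (t + \sigma\cdot x)(\kappa + i\sigma\cdot z) f_j(P,Q),
  \\
  \label{ExplicitB}
  A^b &= \frac{6}{\Lambda} (\kappa \, dt - t \, d\kappa) - \frac32 \im \left( \overline P \, dP - \overline Q \, dQ \right).
\end{align}
\end{subequations}

No negative powers of $\kappa$ remain, and $\Lambda$ vanishes only if $\kappa = 0$ and $x=0$, that is, at the origin. So \eqref{Explicit} defines real analytic fields on the connected set $\R^{1+3}\setminus\{0\}$. They satisfy \eqref{Weyl} on the open subset $\{\kappa>0\}$, and therefore on the whole set.

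Define $(\psi,A)$ by \eqref{Spinors} and \eqref{Explicit} with $b=0$. On the axis $x=0$ we have $\kappa = t^2$ and $\Lambda = t^4$, so $\abs{u_3^0} = \sqrt{48}\,\abs{t}^{-3}$. The Jacobian matrix of $\iota$ there is $t^{-2}I$, so \eqref{Bfield} gives $\abs{B(t,0)} = 12t^{-4}$. This proves (ii).

\subsubsection{Step 3: Decay and concentration}

Let $\abs{t} \le T_0$ with $T_0 \ge 1$. Implicit constants may depend on $T_0$ and $b$. We claim that
\begin{equation}\label{LambdaBound}
  \Lambda \gtrsim \kappa^2 + \abs{x}^2 \gtrsim t^4 + \abs{x}^2 + \abs{x}^4.
\end{equation}
The first inequality holds because $x = z + \kappa b$. For the second, note that $\kappa^2 \gtrsim t^4 + \abs{x}^4$ unless $\abs{t}/2 \le \abs{x} \le 2\abs{t}$, in which case $t^4 + \abs{x}^4 \lesssim \abs{x}^2$.

Consider first $\abs{x} \ge 2T_0$. There $\kappa < 0$, and \eqref{Explicit} still agrees with the formulas in Lemma \ref{InversionLemma}, apart from the sign of $u_j^b$. In this region $\iota$ is bounded, and by homogeneity its derivatives of order $k$ are $O(\abs{x}^{-1-k})$. Hence $A^b$ and all its derivatives are $O(\abs{x}^{-2})$, while $u_j^b$ and all its derivatives are $O(\abs{x}^{-3})$. This proves (i).

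Next let $\abs{x} \le 2T_0$. As $P$ and $Q$ are smooth and homogeneous of degree zero in $(\kappa,z) \neq 0$, we have $\abs{dP} + \abs{dQ} \lesssim \Lambda^{-1/2}$. Also $\abs{\kappa \, dt - t \, d\kappa} \lesssim t^2 + \abs{x}^2 \lesssim \Lambda^{1/2}$. Thus $\abs{A^b} \lesssim \Lambda^{-1/2} \lesssim \abs{x}^{-1}$, and together with the decay at infinity this shows that
\begin{equation}\label{ABound}
  A^b \in L^\infty_{\mathrm{loc}}(\R;L^2).
\end{equation}

Finally, write $u_j^b = tZ_j + (\sigma\cdot x)Z_j$, where
\[
  Z_j = \Lambda^{-3/2}(\kappa + i\sigma\cdot z)f_j(P,Q), \qquad \abs{Z_j} \lesssim \Lambda^{-1}.
\]
By \eqref{LambdaBound}, $\abs{(\sigma\cdot x)Z_j} \lesssim (\abs{x} + \abs{x}^3)^{-1} \in L^2(\R^3)$. So by dominated convergence, $(\sigma\cdot x)Z_j$ tends to $u_j^b(0,\cdot)$ in $L^2$ as $t \to 0$.

For the other term put $x = t^2\xi$. Then $t^{-2}(\kappa,z) \to (1,\xi-b)$ as $t \to 0$. As a function of $(\kappa,z)$, $Z_j$ is homogeneous of degree $-2$ and equals $v_j(z)$ when $\kappa=1$. Consequently $t^4 Z_j(t,t^2\xi) \to v_j(\xi-b)$ pointwise. The convergence also holds in $L^2$, since $t^4\abs{Z_j(t,t^2\xi)} \lesssim (1+\abs{\xi}^2)^{-1}$ by \eqref{LambdaBound}. Scaling back, we conclude that
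\begin{equation}\label{Bubble}
  \lim_{t \to 0} \norm{ u_j^b(t,x) - t^{-3} v_j(t^{-2}x - b) - u_j^b(0,x) }_{L^2_x} = 0.
\end{equation}
The middle term has squared norm $m_j$, concentrates at $x=0$ and tends weakly to zero in $L^2$. This proves (iii).

The last assertion of Theorem \ref{Thm1} is contained in Theorem \ref{Thm3} below.

\section{Blow-up for generic systems of Yang-Mills-Higgs-Dirac type}\label{GenericSection}

Let $G$ be a compact Lie group. Fix an invariant inner product on its Lie algebra $\mathfrak g$, which amounts to choosing the gauge coupling constants. Let $V_+$ and $V_-$ be unitary representations and $V_0$ a real orthogonal representation of $G$, all of finite dimension. We are also given a smooth invariant potential $\mathcal U \colon V_0 \to \R$ and a Yukawa coupling, that is, a real linear equivariant map $Y \colon V_0 \to \mathrm{Hom}(V_+,V_-)$.

The unknowns $\mathcal A_\mu$, $\Psi_\pm$ and $\phi$ take values in $\mathfrak g$, $\C^2 \otimes V_\pm$ and $V_0$, respectively. With $D_\mu = \partial_\mu + \mathcal A_\mu$ and $\mathcal F_{\mu\nu} = \partial_\mu\mathcal A_\nu - \partial_\nu\mathcal A_\mu + [\mathcal A_\mu,\mathcal A_\nu]$, the equations are
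\begin{subequations}\label{Generic}
\begin{gather}
  \label{GenericA}
  i\sigma_+^\mu D_\mu \Psi_+ = Y(\phi)^*\Psi_-,
  \qquad
  i\sigma_-^\mu D_\mu \Psi_- = Y(\phi)\Psi_+,
  \\
  \label{GenericB}
  \langle D_\mu \mathcal F^{\mu\nu}, T \rangle = \im \sum_\pm \Psi_\pm^* \sigma_\pm^\nu T \Psi_\pm - \langle D^\nu\phi, T\phi \rangle,
  \\
  \label{GenericC}
  \langle D^\mu D_\mu\phi + \nabla\mathcal U(\phi), \varphi \rangle = -2\re \Psi_-^* Y(\varphi) \Psi_+,
\end{gather}
\end{subequations}
for all $T \in \mathfrak g$ and $\varphi \in V_0$. The data $(\mathcal A_k,\mathcal F_{0k},\Psi_\pm,\phi,D_0\phi)$ are subject to the Gauss law, which is \eqref{GenericB} for $\nu=0$.

Let $\mathfrak t$ be a maximal abelian subalgebra of $\mathfrak g$. For a unitary representation $V$ and $\lambda \in \mathfrak t$, define the weight space
\[
  V(\lambda) = \{ r \in V \colon \text{$Tr = i\langle\lambda,T\rangle r$ for all $T \in \mathfrak t$} \}.
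\]
We consider two classes of systems.
\begin{itemize}
\item[(a)] \emph{Yang-Mills-Dirac systems.} Here $V_+=V_-=V$, each $Y(\varphi)$ is a multiple of the identity, and there is a $\lambda \neq 0$ with $\dim V(\lambda) \ge 2$ and $\dim V(-\lambda) \ge 1$. The case $V_0 = \{0\}$, with no scalar field, is included.
\item[(b)] \emph{The Standard Model.} Here $G = \mathrm{SU}(3)\times\mathrm{SU}(2)\times\mathrm U(1)$ and $V_0 = (1,2)_3$, while $V_+$ and $V_-$ consist of three copies (generations) of
\[
  (3,1)_4 \oplus (3,1)_{-2} \oplus (1,1)_{-6}
  \qquad\text{and}\qquad
  (3,2)_1 \oplus (1,2)_{-3},
\]
respectively. The symbol $(m,n)_k$ stands for $\C^m\otimes\C^n$ with the defining or trivial actions of $\mathrm{SU}(3)$ and $\mathrm{SU}(2)$, and with $\mathrm U(1)$ charge $k$ (six times the hypercharge). The gauge and Yukawa couplings are arbitrary.
\end{itemize}

\begin{theorem}\label{Thm3}
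Assume (a) or (b), and assume that $\nabla\mathcal U(0) = 0$. Then for any $\phi_\infty \in V_0$ there are data at $t=-1$, satisfying the Gauss law and
\[
  (\mathcal A_k,\mathcal F_{0k},\Psi_\pm,\phi-\phi_\infty,D_0\phi) \in C_c^\infty(\R^3),
\]
for which \eqref{Generic} has no smooth solution on $[-1,0]\times\R^3$.
\end{theorem}

\begin{remark}
The system in Theorem \ref{Thm1} is of type (a), with $G = \mathrm U(1)$ and $V=\C^3$. Other examples are $\mathrm{SU}(2)$ with two doublets, any $G$ with non-abelian Lie algebra and two spinors in the complexified adjoint representation, and $\mathrm{SU}(3)$ with one spinor in the irreducible representation of dimension $27$. So the theorem of Eardley and Moncrief \cite{EM} does not extend to spinor matter in general. Note that (a) does not cover $\mathrm{SU}(3)$ with copies of the defining representation only.
\end{remark}

\begin{remark}\label{MassRemark}
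If $\phi_\infty$ minimises $\mathcal U$, then outside a ball the data are those of a vacuum, in which the spinors have the mass matrix $Y(\phi_\infty)$. For example, take $G = \mathrm U(1)$, $V_0=\R$, $\mathcal U=0$, $Y(\phi) = \phi I$ and $\phi_\infty=M$. In terms of $\phi' = M-\phi$ we get blow-up from compactly supported data for
\[
  \bigl( -i\gamma^\mu(\partial_\mu + ie_jA_\mu) + M \bigr)\psi_j = \phi'\psi_j,
  \qquad
  \square\phi' = \sum \psi_j^*\gamma^0\psi_j,
\]
coupled to \eqref{MDb}, for any mass $M$. In our examples the scalar field cancels the mass in the backward cone of the singularity.
\end{remark}

\subsection{Proof of Theorem \ref{Thm3}}

We embed \eqref{Weyl} into \eqref{Generic}, cut off the data of the singular solution, and appeal to finite speed of propagation.

\subsubsection{Step 1: An algebraic criterion}

Suppose that $h \in \mathfrak g \setminus \{0\}$, $r_j \in V_+$ and $l_j \in V_-$, for $j=1,2,3$, satisfy
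\begin{subequations}\label{Criterion}
\begin{gather}
  \label{C1}
  hr_j = ir_j, \qquad hl_j = -il_j,
  \\
  \label{C2}
  r_j^*Tr_j + l_j^*Tl_j = ie_j\langle h,T\rangle,
  \\
  \label{C3}
  r_j^*Tr_k = l_j^*Tl_k = 0 \quad \text{for $j \neq k$},
  \\
  \label{C4}
  l_j^*Y(\varphi)r_k = 0 \quad \text{for all $j,k$},
\end{gather}
\end{subequations}
for all $T \in \mathfrak g$ and $\varphi \in V_0$. Given a solution $(u_j,A)$ of \eqref{Weyl}, set
\begin{equation}\label{Embedding}
  \mathcal A_\mu = A_\mu h,
  \qquad
  \Psi_+ = \sum u_j \otimes r_j,
  \qquad
  \Psi_- = \sum u_j^c \otimes l_j,
  \qquad
  \phi = 0.
\end{equation}
Then \eqref{GenericA} holds by \eqref{C1} and \eqref{Conjugate}. All commutators vanish, so the left side of \eqref{GenericB} is $\partial_\mu F^{\mu\nu}\langle h,T\rangle$. By \eqref{C2}, \eqref{C3} and \eqref{Conjugate}, the right side is $\sum e_j u_j^*\sigma_+^\nu u_j \langle h,T\rangle$, so \eqref{GenericB} holds. Both sides of \eqref{GenericC} are zero, by $\nabla\mathcal U(0)=0$ and \eqref{C4}. Thus \eqref{Embedding} solves \eqref{Generic}.

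\subsubsection{Step 2: Verification of the criterion}

Assume (a). For $r,r' \in V(\lambda)$ we have
\[
  r^*Tr' = i\langle\lambda,T\rangle \, r^*r' \quad \text{for all $T \in \mathfrak g$}.
\]
This is clear for $T \in \mathfrak t$. Since $\mathfrak t$ is its own centraliser, its orthogonal complement is spanned by the commutators $[T',T'']$ with $T' \in \mathfrak t$ and $T'' \in \mathfrak g$, and on these both sides vanish. The same applies to $-\lambda$. Now take $h = \lambda/\abs{\lambda}^2$, two orthogonal vectors $r_1,r_2 \in V(\lambda)$ and a vector $l_3 \in V(-\lambda)$, all three of length $1/\abs{\lambda}$, and put $r_3=l_1=l_2=0$. Then \eqref{C1}--\eqref{C3} hold, and \eqref{C4} follows from $V(\lambda) \perp V(-\lambda)$.

Now assume (b). Write $T = i(C,C',s)$, where $C$ and $C'$ are traceless hermitian matrices of sizes $3$ and $2$, and $s \in \R$. We take
\[
  h = i\left( \tfrac56 \diag(2,-1,-1), \, 0, \, -\tfrac16 \right).
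\]
In one generation, consider the unit vectors
\[
  \omega_1 = 1 \in (1,1)_{-6},
  \quad
  \omega_2 = \mathbf e_1 \in (3,1)_4,
  \quad
  \omega_3 = \frac{\mathbf e_2\otimes\mathbf e_1 + \mathbf e_3\otimes\mathbf e_2}{\sqrt2} \in (3,2)_1.
\]
They are eigenvectors of $h$ with eigenvalues $i$, $i$ and $-i$. The linear forms $\mu_k(T) = -i\omega_k^*T\omega_k$ are
\[
  \mu_1 = -6s, \qquad \mu_2 = C_{11} + 4s, \qquad \mu_3 = -\tfrac12 C_{11} + s,
\]
and hence
\begin{equation}\label{Relation}
  \mu_1 + \mu_2 + 2\mu_3 = 0.
\end{equation}
Every invariant inner product has the form $\langle T,T\rangle = c_3 \tr C^2 + c_2 \tr C'^2 + c_1s^2$. So $\langle h,T\rangle = \frac52 c_3 C_{11} - \frac16 c_1 s$, which is a linear combination of $\mu_1$ and $\mu_2$. Adding a large multiple of \eqref{Relation}, we can write each of the forms $e_j \langle h,\cdot\rangle$ with positive coefficients:
\[
  e_j\langle h,\cdot\rangle = \alpha_{j1}^2\mu_1 + \alpha_{j2}^2\mu_2 + \alpha_{j3}^2\mu_3, \qquad \alpha_{jk} > 0.
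\]
Let $r_j = \alpha_{j1}\omega_1 + \alpha_{j2}\omega_2$ and $l_j = \alpha_{j3}\omega_3$, placed in the $j$th generation. Then \eqref{C1}--\eqref{C3} hold, since the different summands of $V_\pm$ are invariant and mutually orthogonal. Finally, $\mathrm{SU}(3)$ acts trivially on $V_0$, so $Y(\varphi)$ commutes with the action of $i(\diag(2,-1,-1),0,0)$. The eigenvalues of this element on $\omega_1$, $\omega_2$ and $\omega_3$ are $0$, $2i$ and $-i$, and \eqref{C4} follows.

\subsubsection{Step 3: Localisation of the data}

In this step $u_j$, $A$ and $E$ denote the values at $t=-1$ of the solution \eqref{Explicit} with $b=0$, and $\rho = \sum e_j\abs{u_j}^2 = \nabla\cdot E$. Choose real functions $\chi,\zeta,\eta \in C_c^\infty(\R^3)$ such that
\begin{itemize}
\item $\chi = 1$ for $\abs{x} \le 2$, and $\chi$ is supported in $\abs{x}<3$;
\item $\zeta = 1$ for $\abs{x} \le 4$, and $\zeta$ is supported in $\abs{x}<5$;
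\item $\eta = 1$ for $4 \le \abs{x} \le 5$, and $\eta$ is supported in $\abs{x}>3$.
\end{itemize}
For any smooth function $k$, the vector field $x\int_0^1 k(sx)s^2\,ds$ has divergence $k$. Hence
\[
  E'(x) = E(x) + x\int_0^1 \bigl( (\chi^2-1)\rho \bigr)(sx) \, s^2 \, ds
\]
satisfies $\nabla\cdot E' = \chi^2\rho$, and it agrees with $E$ for $\abs{x} \le 2$. Put $\beta = \nabla\zeta\cdot E'$ and
\[
  u_1' = \chi u_1 + \frac{\eta+\beta}{2} \begin{pmatrix} 1 \\ 0 \end{pmatrix},
  \qquad
  u_2' = \chi u_2,
  \qquad
  u_3' = \chi u_3 + \frac{\eta-\beta}{2} \begin{pmatrix} 1 \\ 0 \end{pmatrix}.
\]
The support of $\chi$ is disjoint from those of $\eta$ and $\beta$, and $\eta\beta = \beta$, so
\[
  \sum e_j\abs{u_j'}^2 = \chi^2\rho + \beta = \nabla\cdot(\zeta E').
\]
We now prescribe the data
\begin{gather*}
  \mathcal A_k = \chi A_k h, \qquad \mathcal F_{0k} = \zeta E_k' h,
  \qquad \phi = (1-\chi)\phi_\infty, \qquad D_0\phi = 0,
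  \\
  \Psi_+ = \sum u_j'\otimes r_j, \qquad \Psi_- = \sum (u_j')^c\otimes l_j.
\end{gather*}
By the computation in Step 1, and since $D_0\phi=0$, they satisfy the Gauss law. They have the required supports, and for $\abs{x} \le 2$ they are the data of the singular solution \eqref{Embedding}.

\subsubsection{Step 4: Uniqueness in the backward cone}

Suppose these data had a smooth solution on $[-1,0]\times\R^3$. On $[-1,0)\times\R^3$ we put both this solution and the singular one in the temporal gauge $\mathcal A_0=0$. The gauge transformations are obtained by solving $\partial_t g = g\mathcal A_0$ with $g=1$ at $t=-1$, so the data do not change.

In temporal gauge we have $\partial_t\mathcal A_k = \mathcal F_{0k}$ and $\partial_t\phi = D_0\phi$. Combine these equations with \eqref{Generic}, the Bianchi identity and $D_0D_k\phi - D_kD_0\phi = \mathcal F_{0k}\phi$. For $\mathcal W = (\mathcal A_k,\mathcal F_{\mu\nu},\Psi_\pm,\phi,D_\mu\phi)$ this gives a system
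\[
  \partial_t\mathcal W + \sum_{k=1}^3 L_k \partial_k\mathcal W = \mathcal N(\mathcal W)
\]
with $\mathcal N$ smooth. The operator on the left is a direct sum of copies of $\partial_t$, the free Maxwell operator, the operators $\sigma_\pm^\mu\partial_\mu$, and the wave operator in first order form. So it is symmetric hyperbolic with constant coefficients and propagation speed one.

Let $\mathcal D(t)$ be the squared $L^2$ norm, over the ball $\abs{x} \le -t$, of the difference of the two solutions $\mathcal W$. For each $\delta>0$ the energy inequality gives $\mathcal D' \le C_\delta \mathcal D$ on $[-1,-\delta]$. Since $\mathcal D(-1)=0$, the solutions agree for $\abs{x} \le -t$ and $-1 \le t < 0$. By part (ii) of Theorem \ref{Thm1}, the gauge invariant quantity $\sum_{k<l} \abs{\mathcal F_{kl}(t,0)}^2$ is then equal to $144\abs{h}^2t^{-8}$. This contradicts smoothness at the origin, and the proofs of Theorems \ref{Thm3} and \ref{Thm1} are complete.

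\section{Non-uniqueness for Maxwell-Dirac after the blow-up}\label{WeakSection}

To prove Theorem \ref{Thm2} we glue two of the solutions \eqref{Explicit} along the forward light cone $\Gamma = \{ t = \abs{x} > 0 \}$. For $b \in \R^3$ set
\[
  (u_j,A) =
  \begin{cases}
    (u_j^b,A^b) &\text{if $t > \abs{x}$},
    \\
    (u_j^0,A^0) &\text{otherwise},
  \end{cases}
\]
and define $\psi$ by \eqref{Spinors}. By \eqref{ABound}, \eqref{Bubble} and the decay at infinity, these fields belong to $L^\infty_{\mathrm{loc}}(\R;L^2)$.

\subsection{The equations across the cone}

Near $\Gamma$, write $O(\kappa^m)$ for $\kappa^m$ times a smooth function. Passing from $0$ to $b$ changes $z$ and $\Lambda$ by $O(\kappa)$. In view of the extra factor $\kappa$ in \eqref{PQ}, it changes $P$ and $Q$ by $O(\kappa^2)$. Hence
\[
  u_j^b - u_j^0 = O(\kappa), \qquad A^b - A^0 = \kappa c,
\]
where $c$ is a smooth one-form. So $(u_j,A)$ is locally Lipschitz away from the origin, and \eqref{WeylA} holds there in the sense of distributions.

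The field $F$ is piecewise smooth, and its jump across $\Gamma$ is
\[
  [F_{\mu\nu}] = c_\nu \partial_\mu\kappa - c_\mu \partial_\nu\kappa.
\]
To obtain \eqref{WeylB} we must check that $\partial^\mu\kappa \, [F_{\mu\nu}] = 0$. Let $X = t\partial_t + x\cdot\nabla$. Then $\partial^\mu\kappa\,\partial_\mu = 2X$ and $X\kappa = 2\kappa$, so on $\Gamma$,
\[
  \partial^\mu\kappa \, [F_{\mu\nu}] = -2c(X) \, \partial_\nu\kappa.
\]
By \eqref{ExplicitB},
\[
  A^b(X) = -\frac{6t\kappa}{\Lambda} - \frac32\im\left( \overline P \, XP - \overline Q \, XQ \right).
\]
Since $X$ maps $O(\kappa^2)$ into itself, both terms change by $O(\kappa^2)$ when we pass from $0$ to $b$. Thus $c(X) = O(\kappa)$, and the jump condition is satisfied.

\subsection{The equations at the vertex}

Split a test function into a part that vanishes near the origin and a part supported in $\abs{t}+\abs{x} \le \varepsilon$, with derivatives of order $k$ of size $O(\varepsilon^{-k})$. The first part contributes nothing to the weak form of \eqref{Weyl}. By the $L^\infty_tL^2_x$ bounds and H\"older's inequality, the second contributes at most a constant times
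\[
  \iint_{\abs{t}+\abs{x} \le \varepsilon} \left( \varepsilon^{-1}\abs{u} + \varepsilon^{-2}\abs{A} + \abs{A}\abs{u} + \abs{u}^2 \right) dx\,dt = O(\varepsilon^{1/2}).
\]
Letting $\varepsilon \to 0$, we see that \eqref{Weyl}, and hence \eqref{MD}, holds in the sense of distributions on all of $\R^{1+3}$.

\subsection{Conservation of charge and inequivalence}

For $t \neq 0$ the current $u_j^*\sigma_+^\mu u_j$ is locally Lipschitz, has zero divergence and is $O(\abs{x}^{-6})$ at infinity. So $\norm{u_j(t)}_{L^2}$ is constant for $t<0$, and also for $t>0$.

Apply \eqref{Bubble} with parameter $b$ in the ball $\abs{x}<t$, and with parameter $0$ outside it. As $t \downarrow 0$ this ball shrinks to a point, while in the variable $t^{-2}x$ it exhausts $\R^3$. Therefore
\[
  \lim_{t \downarrow 0} \norm{ u_j(t,x) - t^{-3}v_j(t^{-2}x - b) - u_j^0(0,x) }_{L^2_x} = 0.
\]
It follows that $\norm{u_j(t)}_{L^2}^2 = m_j + \Vert u_j^0(0) \Vert_{L^2}^2$ for $t>0$. By \eqref{Bubble} with $b=0$, this is also the value for $t<0$. Hence the weak solution is conservative.

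The same limit shows that, as $t \downarrow 0$,
\[
  t^3 \abs{\psi_3(t,t^2\xi)} \longrightarrow \abs{v_3(\xi-b)} = \frac{\sqrt{48}}{1+\abs{\xi-b}^2}
  \quad \text{in $L^2_{\mathrm{loc}}(\R^3)$}.
\]
So $b$ is determined by the gauge invariant function $\abs{\psi_3}$, and Theorem \ref{Thm2} follows.

\end{document}
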